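# Surface bundles over surfaces without multisections

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $h\ge 4$ we construct a genus $h$ surface bundle over a closed surface, with injective monodromy, that has no section over any finite cover of the base. In particular it has no multisection, which answers Problem 2.17 of Kirby's list in the negative. The same bundles have no flat structure whose holonomy preserves a probability measure. Hence not every surface bundle over a surface is symplectically flat.

## 1. Introduction

A *multisection* of a surface bundle $E\to B$ is a nonempty subspace of $E$ that projects to $B$ as a finite unbranched covering. Closed leaves of flat bundles are the basic examples, and Mitsumatsu–Vogt [MV] and Bowden [Bow] studied their self-intersection numbers. Two existence problems lie behind that work. In both, $B$ is a closed surface and the fibre has genus at least two.

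1. Does $E$ always have a multisection? This is Problem 2.17 of Kirby's list [Kir], posed for injective monodromy. Hillman [Hil, Question 4] asks whether $E$ is at least finitely covered by a bundle with a section.
2. Is $E$ always flat? See [BCS, MT]. Can the holonomy even be chosen to preserve area?

**Previous results.** Bundles over surfaces with no section are known [Hil, LLSS], but those results do not exclude sections over finite covers. Chen and Salter [CS] proved that the *universal* bundle of genus $h\ge4$ has no multisection. Their proof uses large abelian subgroups of the mapping class group, which a hyperbolic surface group does not have.

Kotschick and Morita [KM] proved that every surface bundle over a surface becomes flat, with area-preserving holonomy, after fibre sum with a trivial bundle. Bestvina, Church and Souto [BCS] obstructed flat structures that are required to preserve a given section or a given symmetry. Chen and Markovic [CM] proved that the Torelli group is not realized by area-preserving homeomorphisms.

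**Theorem A.** *For every $h\ge4$ there is an oriented bundle $\Sigma_h\to E\to B$ over a closed oriented surface, with signature zero and injective monodromy $\rho:\pi_1B\to \mathrm{Mod}(\Sigma_h)$, such that:*

1. *No pullback of $E$ to a finite cover of $B$ has a section. Thus $E$ has no multisection, and $\pi_1E\to\pi_1B$ splits over no subgroup of finite index.*
2. *No restriction of $\rho$ to a subgroup of finite index lifts to an action on $\Sigma_h$ by homeomorphisms preserving a Borel probability measure. In particular, $E$ has no flat structure with area-preserving holonomy.*

In genus two the Weierstrass points always form a multisection. We do not settle genus three, nor flatness without an invariant measure.

An existence statement for multisections in signature zero is quoted in the arXiv version of [Sal, Theorem 6.2]. The construction in [Ham, Proposition 3.15] gives *branched* multisections. Theorem A shows that branching cannot always be removed, even in signature zero.

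Both parts of Theorem A follow from one statement. Consider the space of continuous maps $s:\tilde B\to E$ lying over the universal covering $\tilde B\to B$, with the compact-open topology. A **measured multisection** is a compactly supported probability measure on this space that is invariant under the deck group.

**Theorem B.** *The bundles of Theorem A have no measured multisection.*

A section over a finite cover gives a finite orbit of maps $s$, hence a measured multisection. A flat structure with an invariant probability measure gives one by taking the leaf through a random point of a fibre. If the flat structure exists only over a finite cover, average over cosets. So Theorem B implies (1) and (2).

**Outline.** We take a torus bundle with Fuchsian monodromy over a surface with boundary. We remove $h-1$ disjoint sections that are, on average, evenly spaced along every boundary circle, and we double the fibre (§3). Over the boundary the fibre contains a distinguished multicurve $H$. The *drift* of a measured multisection is the rate at which it crosses $H$ there.

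Even spacing forces the drift to exceed a positive constant (§§5–6). But if we double the base, gluing by a high power of the twist along $H$, every measured multisection of the closed bundle has small drift (§4).

The quadratic inequality in §6 was suggested by the definiteness of the intersection form on the parabolic cohomology of elliptic modular surfaces (Eichler–Shimura, Shioda). The count in §4 is a measured version of Dunwoody's track counting. Neither theory is needed to read the proof.

## 2. Conventions

**The Farey tessellation.** Its vertices are the pairs $\pm\xi$ of primitive integral linear forms on $\mathbb R^2$. A triangle $\Delta$ has representatives $\xi_1,\xi_2,\xi_3$ with sum zero, unique up to a common sign, and any two of them form a basis. Across the edge $\{\xi_1,\xi_2\}$ lies the triangle with representatives $\xi_1,-\xi_2,\xi_2-\xi_1$.

We number the vertices of a triangle so that their kernels are in counterclockwise cyclic order. Adjacent triangles then orient their common edge oppositely. The *metric of $\Delta$* is the Euclidean metric on $\mathbb R^2$ in which the lines $\xi_i\in\mathbb Z$ cut out equilateral triangles of side 1.

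A *corner* is a triangle together with one of its vertices. The corners at a given vertex form a sequence $\dots,c,c+1,\dots$, ordered by the orientation.

Let $\Gamma$ be a subgroup of finite index in the congruence subgroup $\Gamma(3)<SL_2(\mathbb Z)$. It acts freely on the dual tree of the tessellation, and an element fixing $\pm\xi$ fixes $\xi$. Let $\tilde B^0$ be an invariant regular neighbourhood of the dual tree, and put $B^0=\tilde B^0/\Gamma$. The surface $\tilde B^0$ has one boundary line $\beta_\xi$ for each vertex. On $\beta_\xi$ we mark, equivariantly and in order, one point $b_c$ for each corner $c$ at $\xi$.

**Averages.** Our random data will be a map $s$ drawn from a measured multisection, together with auxiliary choices of invariant law. Let $u$ be a function on triangles, edges or corners, constructed equivariantly from these data. Define $\operatorname{Av}u$ to be the sum of the expectations of $u$ over a set of $\Gamma$-orbit representatives, divided by the number of orbits of triangles. The *density* of a random set is the average of its indicator. For example, the set of all corners has density 3.

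We use *mass transport*: if objects send nonnegative mass to one another by an equivariant rule, the average mass sent equals the average mass received. This is a reindexing of a sum over $\Gamma$. For fixed parameters, compactness of the support makes all the crossing numbers below bounded.

**Blocks.** Given $N$, cut the corners at each vertex into blocks of $N$ consecutive corners, using independent uniform offsets. Let $\hat b_c$ be the marked point of the first corner in the block of $c$. A *step* is a pair $(\hat b_c,\hat b_{c+1})$ with distinct entries. Steps have density $3/N$.

If $D$ is an equivariantly defined pseudometric on the marked points of each boundary line, then
$$\operatorname{Av}D(\hat b_c,\hat b_{c+1})=\tfrac1N\operatorname{Av}D(b_c,b_{c+N}).\tag{1}$$
By subadditivity, this converges to its infimum as $N\to\infty$.

## 3. The bundles

Put $n=h-1\ge3$.

### 3.1 Evenly spaced sections

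Let $V=\{y\in\mathbb R^n:\sum y_j=0\}$ and $\Lambda=V\cap\mathbb Z^n$, and let $P:\mathbb R^n\to V$ be the orthogonal projection. An *alcove* is a component of
$$\{y\in V:y_i-y_j\notin\mathbb Z\text{ for all }i\ne j\}.$$
Each alcove is obtained from the simplex $y_1>\dots>y_n>y_1-1$ by permuting coordinates and translating by $\Lambda$. The coordinates of its barycentre are equally spaced modulo 1. Its $n$ vertices are at squared distance $(n^2-1)/(12n)$ from the barycentre.

For $y$ in an alcove, let $e(y)$ be the barycentre minus $y$. The function $e$ descends to $V/\Lambda$ and has mean zero on each alcove. The barycentric coordinates $t_i$ of a uniform point of a simplex with $n$ vertices satisfy $\mathbb E\,t_it_j=(1+\delta_{ij})/(n(n+1))$. Hence, on each alcove,
$$\mathbb E|e|^2=\frac1{n+1}\cdot\frac{n^2-1}{12n}=\frac{n-1}{12n}.\tag{2}$$

Let $W=\{x\in(\mathbb R^2)^n:\sum x_j=0\}$, with integer lattice $W_{\mathbb Z}$. Write $\xi(x)=(\xi(x_j))_j\in V$.

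A *configuration* for $\Gamma$ is a continuous map $x:\tilde B^0\to W$ such that:

- $x(gb)-g\,x(b)\in W_{\mathbb Z}$ for $g\in\Gamma$;
- the points $x_1(b),\dots,x_n(b)$ are always distinct modulo $\mathbb Z^2$;
- for each $\xi$, the set $\xi(x(\beta_\xi))$ lies in a single alcove.

Let $a(\xi)$ be the barycentre of that alcove. For a triangle put
$$\kappa=a(\xi_1)+a(\xi_2)+a(\xi_3).$$
This is $\Gamma$-invariant and changes sign with the representatives. For a corner $c$ at $\xi$ put
$$\kappa_m(c)=\frac1m\sum_{k=0}^{m-1}\kappa(c+k),$$
where the representatives of each triangle are chosen to include $\xi$.

**Proposition 1.** *For every $K>0$ there are $\Gamma$, a configuration and $m\geq1$ such that $|\kappa|\le\sqrt n$ and*
$$\operatorname{Av}|\kappa|^2-2K\operatorname{Av}|\kappa_m|>\frac1{4n}.\tag{3}$$
*The first average is over triangles and the second is over corners.*

*Proof.* Let $G_0$ be the quotient of the dual tree by $\Gamma(3)$. It carries a flat bundle with fibre $W/W_{\mathbb Z}$, which we give volume 1.

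Over an edge with forms $\xi_1,\xi_2$, these forms identify the fibre with $(V/\Lambda)^2$. Call a product of two alcoves a *coarse cell*. Over a vertex, call the image of a nonempty set $\{\xi_i(x)\in A_i,\ i=1,2,3\}$, with the $A_i$ alcoves, a *fine cell*. Cells are open convex rational polytopes. At either end of an edge, the fine cells subdivide the coarse cells.

Choose $D$ so that $D\operatorname{vol}(C)$ is an integer for every fine cell $C$, and take that many vertices labelled $C$. For each edge of $G_0$ and each coarse cell over it, equally many vertices at the two ends have labels contained in that cell. Join them by a uniformly random bijection, independently for each edge and cell. This gives a random covering $G\to G_0$ of degree $D$.

Choose a point in the label of each vertex, and join adjacent points by segments inside the coarse cells. This is a section of the flat bundle over $G$. Each component of $G$ is the quotient of the dual tree by some $\Gamma$. Lift the section to $W$ and extend it by the natural retraction of $\tilde B^0$ onto the tree. The result is a configuration, since over an edge both $\xi_1(x)$ and $\xi_2(x)$ stay in alcoves.

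At a vertex, $\kappa=\sum_i e(\xi_i(x))$ for any $x$ in its label. So $|\kappa|\le3\sqrt{n/12}\le\sqrt n$. For uniform $x\in W/W_{\mathbb Z}$, the three variables $\xi_i(x)$ are uniform and pairwise independent. By (2), the average of $|\kappa|^2$ over $G$ is therefore
$$\frac{n-1}{4n}>\frac1{4n}.$$
For the same reason, $\kappa$ has mean zero conditional on the alcove containing $\xi_1(x)$.

Now start at a uniform corner of $G$ and walk $m$ steps around its Farey vertex $\xi$. The edges crossed have forms $\xi,\zeta+k\xi$ and coarse cells $A\times A_k$. As $D\to\infty$, the probability of revisiting a vertex tends to zero. So the sequence of labels converges in law to the following stationary Markov chain. Given $A\times A_k$, choose $(y,y')$ uniformly in it. The next label is the fine cell of that point, and $A_{k+1}$ is the alcove containing $y'+y$.

For fixed $A$ this finite chain is irreducible. Indeed, suppose a nonempty set of alcoves in $V/\Lambda$ is closed under transitions. The closure of its union is then mapped into itself by translation by every $y\in A$. Some such $y$ has dense positive multiples, so the set contains all alcoves.

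By the ergodic theorem for finite Markov chains, the expected average of $|\kappa_m|$ is as small as we like if we take first $m$ and then $D$ large. Hence (3) holds for some $G$, and therefore for one of its components. ∎

Fix such a configuration for $K=14\sqrt n$. A small equivariant perturbation makes it smooth.

### 3.2 Doubling the fibre

The $x_j$ are disjoint sections of the torus bundle $(\tilde B^0\times\mathbb R^2/\mathbb Z^2)/\Gamma$. Remove small open discs around them and double each fibre along its boundary. We obtain a bundle $E^0\to B^0$ with closed fibre $F$ of genus $n+1=h$. Let $\nu=\nu_1\cup\dots\cup\nu_n$ be the curves along which we doubled.

Over $\beta_\xi$, the circles $\{\xi=\xi(x_j)\bmod1\}$ in the torus are disjoint. If the discs are small, each circle meets only its own disc and leaves an arc in the holed torus. Its double is a simple closed curve $H_{\xi,j}\subset F$. This curve meets $\nu_j$ twice and misses the other $\nu_i$. Put $H=\bigcup_jH_{\xi,j}$.

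The components of $F\setminus(H\cup\nu)$ are essential annuli. The monodromy around a boundary circle preserves each curve of $H\cup\nu$, with its orientation and its sides. We may therefore take it to be the identity near $H\cup\nu$.

We call the lifts of these curves to the universal cover $\tilde F$ *$H$-lines* and *$\nu$-lines*. The $\nu$-lines are defined over all of $\tilde B^0$. Two $\nu$-lines form a *$\xi$-pair* if they are consecutive along an $H$-line over $\beta_\xi$.

**Lemma 2.**

(a) *Over a boundary line, the union of the $H$-lines and the $\nu$-lines contains no circuit.*

(b) *Suppose two lifts of $\nu_j$ form a $\xi$-pair. If $\xi'\neq\pm\xi$ and $i\ne j$, then some lift of $H_{\xi',i}$ is disjoint from both and separates them.*

*Proof.* (a) A circuit would enclose a bounded complementary region. But all complementary regions are universal covers of essential annuli.

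(b) The two lines bound a common copy $U$ of the universal cover of the holed torus. Map $U$ to the plane. The lines cover circles around two points of $x_j+\mathbb Z^2$ that differ by a generator $v$ of $\ker\xi\cap\mathbb Z^2$. This remains true over all of $\tilde B^0$.

Since $\xi'(v)$ is a nonzero integer, over $\beta_{\xi'}$ some line $\{\xi'=\xi'(x_i)+k\}$, $k\in\mathbb Z$, separates these two circles. One of the arcs of its preimage in $U$ therefore separates the two $\nu$-lines. The $H$-line through this arc misses all lifts of $\nu_j$, and by (a) it never returns to $U$. ∎

### 3.3 Doubling the base

Let $\phi$ be the automorphism of $E^0|_{\partial B^0}$ that performs $M$ Dehn twists along every component of $H$. Take two copies $E^\pm\to B^\pm$ of $E^0\to B^0$ and put
$$E_M=E^+\cup_\phi E^-\longrightarrow B=B^+\cup B^-.$$
Over a gluing circle, the fibre contains $H$, $\nu^+=\nu$ and $\nu^-=\phi(\nu)$. We will show that $E_M$ satisfies Theorems A and B for all large $M$.

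## 4. Gluing forces small drift

Take a measured multisection of $E^0$. Over a boundary line, lift $s$ to a path in $\tilde F$. Let $D(b,b')$ be the number of $H$-lines separating $s(b)$ from $s(b')$. Points lying on lines are assigned to a side using fixed coorientations.

Let $\tau_N$ be the quantity (1) for this $D$. The **drift** is $\tau=\lim\tau_N$.

**Proposition 3.** *If $M>3$, the restriction to $E^+$ of any measured multisection of $E_M$ has drift at most $12/(M-3)$.*

*Proof.* For a step on $\beta_\xi$, let $r^\pm$ be the number of $\xi$-pairs of $\nu^\pm$-lines both of which separate the two values of $s$. We bound these numbers from below and from above.

*Lower bound.* Let $l',l,l''$ be three consecutive $H$-lines crossed by a step. Number the $\nu^+$-lines meeting $l$ consecutively as $v_k$, $k\in\mathbb Z$.

By Lemma 2(a), $l'$ meets at most one $v_k$. So there is $k'$ such that $l'$ lies strictly ahead of $v_k$ for $k<k'$ and strictly behind $v_k$ for $k>k'$. Define $k''$ in the same way for $l''$. Every $v_k$ with $k$ strictly between $k'$ and $k''$ separates the two values of $s$. This gives at least $|k'-k''|-2$ pairs.

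Choose the lift of $\phi$ that is the identity on the region between $l'$ and $l$, away from the twisting collars. On the region between $l$ and $l''$ it acts as the $\pm M$-th power of the primitive deck translation along $l$. That translation shifts the indices by 2. Hence for $\nu^-$ the difference $k'-k''$ is replaced by $k'-k''\pm2M$.

So $l$ contributes at least $2M-4$ to $r^++r^-$. By Lemma 2(a), different lines $l$ give different pairs. At most two of the $H$-lines crossed by a step fail to be the middle line of such a triple. Therefore
$$\operatorname{Av}(r^++r^-)\ge(2M-4)(\tau_N-6/N).\tag{4}$$

*Upper bound.* We work over $B^+$; the other side is identical. Let $T$ be the tree dual to the $\nu^+$-lines, and lift $s$ to the universal cover of $E^+$. Give each corner $c$ the vertex of $T$ containing $s(\hat b_c)$.

Form a complex whose vertices are the corners. It has one triangle for each Farey triangle. For each Farey edge it has one quadrilateral, spanned by the four corners at that edge. Cut the quadrilaterals equivariantly by diagonals. The triangles of this complex have density 4, its dual graph is a tree, and its boundary sides are the pairs $(c,c+1)$. Each side determines a geodesic of $T$, and each triangle a tripod.

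Fix a segment $I$ of length two in $T$. In each triangle, zero or two sides contain $I$, except possibly when the midpoint of $I$ is the centre of the tripod. In that case at most one side contains $I$. A triangle has at most three segments that lie in exactly one side.

The sides containing $I$ thus form disjoint chains. A chain can end only on the boundary or at a tripod centre, and the ends at centres have density at most 12. Almost surely no chain has exactly one end. Otherwise, let each side of such a chain send unit mass to its end. Every side would send bounded mass, while the average mass received would be infinite.

Each pair counted by $r^+$ is a segment $I$ in a boundary side. Follow its chain to the other end. There are three cases.

(i) *The end is at a tripod centre.* These pairs have density at most 12.

(ii) *The end is at a step on another boundary line.* By Lemma 2(b), this step crosses an $H$-line lying strictly between the two lines of the pair. Different segments of the same step give different $H$-lines. So these pairs have density at most $\tau_N$.

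(iii) *The end is at another step on the same boundary line.* Then the first edge of $I$ is traversed by two different steps. Let $\theta_N$ be the density of such repeated traversals. Let $\delta_N\to\delta$ be the quantity (1) for the metric of $T$.

Among $q$ consecutive steps, an edge traversed $r\ge2$ times contributes at least $r/2$ to the difference between the total length and the distance between the endpoints. The average of this difference is $\delta_N-\delta_{qN}$. Letting $q\to\infty$ gives $\theta_N\le2(\delta_N-\delta)$, which tends to zero as $N\to\infty$.

Thus $\operatorname{Av}r^\pm\le12+\tau_N+o(1)$. Together with (4) this gives $(2M-4)\tau\le24+2\tau$. ∎

## 5. Small drift forces small triangles

Take a measured multisection of $E^0$. Fold the doubled fibre onto the holed torus, and lift the resulting map to $z:\tilde B^0\to\mathbb R^2$. Each map
$$w_j=z-x_j$$
avoids $\mathbb Z^2$. The *level* of a plane strip $\{k<\xi<k+1\}$, $k\in\mathbb Z$, is $k+\frac12$. It changes sign with $\xi$.

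**Proposition 4.** *For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $\tau<\eta$, then for each $j$ one can randomly assign to every corner at $\xi$ a plane $\xi$-strip so that:*

- *the corners $c$ whose strip differs from that of $c+1$ have density less than $\varepsilon$;*
- *the triangles whose three levels do not sum to $\pm\frac12$ have density less than $\varepsilon$.*

*The assignment is equivariant: the strips move with $w_j$ under integer translations and under $\Gamma$.*

The constant $\eta$ does not depend on the measured multisection. The proof occupies this section.

### 5.1 A nonnegative coboundary

Let $Y$ be the universal cover of $\mathbb R^2\setminus\mathbb Z^2$. We call its projection to the plane *development*. A *puncture* is a point added in the metric completion of $Y$.

A *$\xi$-arc* is a lift of a segment between consecutive lattice points on a line $\xi\in\mathbb Z$. The $\xi$-arcs cut $Y$ into *$\xi$-strips*, each of which develops isometrically onto a plane strip. Let $T_\xi$ be the dual tree. The $\xi$-strips adjacent to a puncture $p$ form a line $\mathcal L_p$ in $T_\xi$.

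The angle at $p$ is real valued, and each strip adjacent to $p$ occupies an interval $(\alpha,\alpha+\pi)$. For two such strips $\ell,\ell'$ of different directions, put
$$\mu_p(\ell,\ell')=\Big\lfloor\frac{\alpha'-\alpha}{\pi}\Big\rfloor+\frac12,\qquad
\psi_p=\begin{cases}0&\text{if }|\mu_p|=\frac12,\\ \mu_p&\text{otherwise.}\end{cases}$$
Both functions are antisymmetric and independent of the Euclidean metric. We have $\psi_p=0$ exactly when the two intervals overlap.

Take three strips $\ell_1,\ell_2,\ell_3$ adjacent to $p$, with the directions of a Farey triangle. In its metric, $\alpha_{i+1}-\alpha_i\in\frac\pi3+\pi\mathbb Z$. So the numbers $\mu_i=\mu_p(\ell_i,\ell_{i+1})$ sum to $\frac12$, and
$$\sum_i\psi_p(\ell_i,\ell_{i+1})=\tfrac12\Big(1-\#\{i:\mu_i=\tfrac12\}+\#\{i:\mu_i=-\tfrac12\}\Big).\tag{5}$$
Call the triple *legal* if some $\mu_i=\frac12$, that is, if two of the intervals differ by a shift of $\pi/3$. The sum (5) is zero for a legal triple and at least $\frac12$ otherwise.

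Say that three strips *surround* a lattice point $v$ if the sign of $\xi_i-\xi_i(v)$ on the $i$-th developed strip is independent of $i$. We need two facts.

**(L1)** A legal triple at $p$ does not surround the image of $p$. Indeed, for a surrounding triple the intervals differ by $\pm2\pi/3$ modulo $2\pi$.

The arcs of the three directions cut $Y$ into equilateral *tiles*, whose dual graph is a trivalent tree.

**(L2)** Let $p$ be the vertex of a tile opposite its $\xi_i$-side. If the other two strips of a legal triple at $p$ contain the tile, then so does the $i$-th. Indeed, measured from the bisector of the tile, the midpoints of those two intervals are $\pm\pi/3$. The remaining midpoint lies in $\pi\mathbb Z$, so it must be $0$.

Fix an integer $R\ge20$. We define two projections $\pi_p^0,\pi_p^1:T_\xi\to\mathcal L_p$ on vertices. The first is the nearest-point projection.

For the second, suppose $\ell\notin\mathcal L_p$, and let $\sigma$ be the first arc on the way from $\pi_p^0\ell$ to $\ell$. Suppose further that $\sigma$ lies on the same boundary line of $\pi^0_p\ell$ as $p$, and is among the $R$ arcs nearest to $p$ in its direction along that line. Then $\pi^1_p\ell$ is the neighbour of $\pi^0_p\ell$ across the arc at $p$ that points towards $\sigma$. In all other cases, $\pi_p^1\ell=\pi_p^0\ell$.

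For strips $\ell_1,\ell_2$ whose directions span a Farey edge, define
$$f(\ell_1,\ell_2)=\frac14\sum_p\ \sum_{a,b\in\{0,1\}}\psi_p(\pi_p^a\ell_1,\pi_p^b\ell_2).$$

**Lemma 5.** *This sum has finitely many nonzero terms, and $f$ is $6R$-Lipschitz in each variable.*

*Proof.* Move one strip across an arc $\sigma$. Its projections can change only at the $2R$ punctures nearest to $\sigma$ on each of the two boundary lines containing $\sigma$. Each projection moves by at most one step, which changes $\psi_p$ by at most $3/2$. So it suffices to show that all terms vanish when $\ell_1$ and $\ell_2$ share a point $u$.

The arcs of the two directions cut $Y$ into parallelograms, dual to a tree. Let $S$ be the parallelogram at $p$ that is nearest to $u$ in this tree. Both $\pi^0_p\ell_1$ and $\pi^0_p\ell_2$ contain $S$, so they overlap.

Suppose $\pi^1_p\ell_1\neq\pi_p^0\ell_1$. Then the path to $u$ leaves $S$ through the $\xi_2$-side not containing $p$, so $\pi_p^1\ell_2=\pi_p^0\ell_2$. This strip contains the $\xi_1$-side of $S$ at $p$, and $\pi_p^1\ell_1$ lies across that side. So these strips overlap too. The case $\pi^1_p\ell_2\ne\pi_p^0\ell_2$ is symmetric. ∎

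Lift $w_j$ to $Y$, and let $u(c)$ be its value at $\hat b_c$. To make these points generic, replace the point of each block by a uniformly random point of the closed tiles containing it, using the first triangle of the block. Let $\ell(c)$ be the $\xi$-strip containing $u(c)$.

Over $\beta_\xi$, folding and subtracting $x_j$ sends the complement of $H$ into the complement of the $\xi$-arcs. Hence
$$\operatorname{Av}d_{T_\xi}\big(\ell(c),\ell(c+1)\big)\le\tau_N+6/N.$$

For a Farey triangle, write $u_i$ and $\ell_i$ for the points and strips of its corners. Call the triangle **good** if $(\pi_p^{a_1}\ell_1,\pi_p^{a_2}\ell_2,\pi_p^{a_3}\ell_3)$ is legal for every puncture $p$ and all $a_i\in\{0,1\}$.

The quantity $\sum_if(\ell_i,\ell_{i+1})$ is the sum over $p$ of the mean of (5) over these eight triples. It is therefore nonnegative, and at least $1/16$ if the triangle is not good. Regroup its terms by edges. Antisymmetry and Lemma 5 give
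$$\text{density of triangles that are not good}\ \le\ 96R\,(\tau_N+6/N).\tag{6}$$

### 5.2 Good triangles

The *centre* $t$ of a Farey triangle is the median, in the tree of tiles, of the tiles containing $u_1,u_2,u_3$. *Leg $i$* is the geodesic from $t$ to the tile of $u_i$. Its $\xi_i$-arcs form the geodesic in $T_{\xi_i}$ from the strip $S_i\supset t$ to $\ell_i$.

Distances below are measured after development, in the metric of the triangle.

**Lemma 6.** *In a good triangle, suppose two consecutive $\xi_i$-arcs of leg $i$ lie on opposite sides of their common strip. Then their distance exceeds $R-2$.*

*Proof.* Let the arcs be $\sigma'$ and then $\sigma$, and let $S$ be the strip. Let $t'$ be the tile of $S$ with side $\sigma'$, and let $p$ be its opposite vertex.

For $k\ne i$, the point $u_k$ lies on the other side of $\sigma'$ from $t'$. So $\pi_p^0\ell_k$ contains $t'$. By (L2), $\pi^0_p\ell_i=\pi_p^1\ell_i=S$. Since $\sigma$ lies on the same boundary line of $S$ as $p$, it is not among the $R$ nearest arcs in its direction. Finally, $p$ is within distance 1 of every point of $\sigma'$. ∎

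**Lemma 7.** *Suppose two adjacent good triangles have the same points $u_1,u_2$ at their common vertices. Then their centres are joined by a path in $Y$ whose development has diameter at most 4.*

*Proof.* In the tree of parallelograms, both centres lie on the geodesic from $u_1$ to $u_2$. The part between them lies in leg 1 of one triangle and in leg 2 of the other.

Read this part as a reduced word in the two lattice directions $\mathsf a,\mathsf b$. By Lemma 6 it contains no subword $\mathsf a^\epsilon\mathsf b^k\mathsf a^\epsilon$ or $\mathsf b^\epsilon\mathsf a^k\mathsf b^\epsilon$ with $\epsilon=\pm1$ and $|k|\le1$. So its letters alternate, and each is the inverse of the letter two places earlier. Such a path stays in the four parallelograms around one lattice point. ∎

Call a $\xi_i$-strip $\ell_i'$ on leg $i$ *admissible* if:

- all $\xi_i$-arcs of the leg before it are within distance $R/4$ of $t$;
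- the next $\xi_i$-arc of the leg, if there is one, is at distance greater than 1 from $t$.

**Lemma 8.** *In a good triangle, the levels of any three admissible strips $\ell_1',\ell_2',\ell_3'$ sum to $\pm\frac12$.*

*Proof.* By Lemma 6, the $\xi_i$-arcs before $\ell_i'$, if there are any, all develop into one line $r_i$ bounding the image of $S_i$. So the levels of $\ell_i'$ and $S_i$ differ by at most 1.

*Claim.* Let $p$ be a puncture on the boundary of $S_i$ within distance 1 of $t$. Then one of $\pi_p^0\ell_i,\pi_p^1\ell_i$ develops on the same side of the line $\xi_i=\xi_i(p)$ as $\ell_i'$.

The arc after $\ell_i'$ does not end at $p$. So $\pi_p^0\ell_i$ occurs on the leg no later than $\ell_i'$. If the two strips are equal, the claim holds. Otherwise $r_i$ is defined, and there are two cases.

- If $p$ does not develop into $r_i$, then $\pi^0_p\ell_i=S_i$, which is on the required side.
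- If $p$ develops into $r_i$, then the arc after $\pi_p^0\ell_i$ lies on the same boundary line as $p$, within distance $R/4+2$. So $\pi^0_p\ell_i$ and $\pi^1_p\ell_i$ lie on opposite sides, and one of them is on the required side.

This proves the claim. By goodness and (L1), the strips $\ell_i'$ surround no vertex of $t$.

After a common sign change and the addition of integer constants, the $\xi_i$ become affine functions $y_i$ with $y_1+y_2+y_3=1$ and $t=\{y_1,y_2,y_3>0\}$. The vertices of $t$ are the unit vectors. The strip $\ell_i'$ develops onto $\{k_i<y_i<k_i+1\}$ with $k_i\in\{-1,0,1\}$. We must show that $\sum k_i\in\{-1,0\}$.

If $\sum k_i\le-2$, some vertex $v$ of $t$ has $y_i(v)\geq k_i+1$ for all $i$. If $\sum k_i\ge1$ and all $k_i\ge0$, some vertex has $y_i(v)\le k_i$ for all $i$. In both cases that vertex is surrounded, which is impossible.

Up to order, only $(k_1,k_2,k_3)=(1,1,-1)$ remains. Let $t'$ be the tile adjacent to $t$ across $y_3=0$. Its third vertex $p$ develops to $(1,1,-1)$, which is surrounded. Since $t'\subset S_1\cap S_2$, the claim applies to $p$ for $i=1,2$.

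Moreover, $\pi^0_p\ell_3$ is the $\xi_3$-strip of $t'$. Otherwise leg 3 would enter that strip through the common side of $t$ and $t'$ and leave through an arc at $p$, contrary to Lemma 6. This strip has the same level as $\ell_3'$. So one of the eight projected triples at $p$ surrounds its image, contrary to (L1). ∎

### 5.3 Proof of Proposition 4

Choose $L>3/\varepsilon$. Let $N$ be a multiple of $L$, and cut each block into *windows* of $L$ corners. Call a window *regular* if all its triangles are good and any two consecutive ones have the same points at their common vertices. By (6), the corners in irregular windows have density at most
$$3L\big(96R(\tau_N+6/N)+1/N\big).\tag{7}$$

Consider a regular window at $\xi$. The metrics of its triangles are bi-Lipschitz equivalent, with a constant depending only on $L$. By Lemma 7 there is a plane disc $Q$ about the barycentre of the first developed centre, with radius depending only on $L$, that contains:

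- the developments of paths joining consecutive centres;
- the closed 1-neighbourhood of each developed centre, in its own metric.

Choose $R=R(L)\geq 20$ so that $Q$ has diameter at most $R/4$ in all these metrics.

The legs towards the common point $u(c)$ of the window differ only in $\xi$-arcs that separate two centres. All such arcs develop to meet $Q$. So the first $\xi$-arc of the leg whose development misses $Q$ is the same throughout the window. Let $\ell'$ be the strip just before it, or put $\ell'=\ell(c)$ if there is no such arc. Then $\ell'$ is admissible for every triangle of the window.

Assign the development of $\ell'$ to all corners of a regular window, and the development of $\ell(c)$ to all corners of an irregular one. The assignment changes only between windows, so its changes have density at most $3/L<\varepsilon$.

By Lemma 8, the levels sum to $\pm\frac12$ on every triangle whose three corners lie in regular windows. Put $\eta=\varepsilon/(300LR)$. If $\tau<\eta$ and $N$ is large, then (7) is less than $\varepsilon$. ∎

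## 6. Even spacing forces positive drift

**Proposition 9.** *There is $\eta>0$ such that every measured multisection of $E^0$ has drift at least $\eta$.*

*Proof.* Let $\varepsilon>0$, take $\eta$ from Proposition 4, and suppose $\tau<\eta$. Implied constants below depend only on $n$ and $m$.

Apply Proposition 4 for each $j$. For a corner $c$ at $\xi$, let $\lambda(c)\in(\frac12+\mathbb Z)^n$ be the vector of levels, and put
$$d(c)=P\lambda(c)+a(\xi)\in V.$$
This changes sign with $\xi$. It is equivariantly defined and independent of the lift $z$, because
$$d(c)=P\big(\lambda(c)-\xi(w(b_c))\big)+e\big(\xi(x(b_c))\big),\qquad w=(w_1,\dots,w_n).$$

The coordinates of $d(c)$ are equally spaced modulo 1. In particular, any two differ by at least $1/n$. Hence
$$|d(c)|^2\ge\frac{n^2-1}{12n}.\tag{8}$$
Outside a set of corners of density $O(\varepsilon)$, we have $d(c)=d(c+1)$. Outside a set of triangles of density $O(\varepsilon)$, the sum of the three vectors $\lambda$ has all entries $\pm\frac12$, so
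$$|d_1+d_2+d_3-\kappa|^2\le n/4.\tag{9}$$

Put $q_k=-\langle d_i,d_j\rangle$ for $\{i,j,k\}=\{1,2,3\}$. Expanding (9) and using (8) gives
$$2\sum_kq_k+2\sum_i\langle d_i,\kappa\rangle\ \ge\ |\kappa|^2-\frac1{4n}.\tag{10}$$

The left side has no uniform bound, so we truncate it. Put $C=2\sqrt n$, so that $K=7C$. Let $d^*=d$ if $|d|\le K$, and $d^*=0$ otherwise. Let $[q]$ be the point of $[-K^2,K^2]$ nearest to $q$. Define
$$\Phi=2\sum_k[q_k]+2\sum_i\langle d_i^*,\kappa\rangle.$$
We claim that (9) implies
$$\Phi\ge|\kappa|^2-\frac1{4n}.\tag{11}$$

If no truncation occurs, this is (10). Otherwise we show that $\Phi\ge C^2$, which suffices. Put $v=d_1+d_2+d_3$, so that $|v|\le C$. Then
$$2\sum q_k=\sum|d_i|^2-|v|^2,\qquad q_i+q_j=|d_k|^2-\langle d_k,v\rangle\ge-C^2,$$
and the second term of $\Phi$ is at least $-6KC=-42C^2$.

- Suppose all $|q_k|\le K^2$ but some $|d_i|>K$. Then $\Phi\ge49C^2-C^2-42C^2\ge C^2$.
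- Suppose some $|q_k|>K^2$. Then the largest of the three, say $q_1$, is at least $K^2-C^2$. Also $[q_2]+[q_3]\ge-C^2$, because truncation is odd, monotone and 1-Lipschitz. So $\Phi\ge2(49-2)C^2-42C^2\ge C^2$.

This proves (11). Since $\Phi$ is bounded in terms of $n$,
$$\operatorname{Av}\Phi\ge\operatorname{Av}|\kappa|^2-\frac1{4n}-O(\varepsilon).\tag{12}$$

We now bound $\operatorname{Av}\Phi$ from above. Across an edge, the representatives $\xi_1,\xi_2$ become $\xi_1,-\xi_2$. So the two terms $[q_k]$ belonging to that edge cancel, unless $d$ jumps at one of its ends. Hence $\operatorname{Av}\sum_k[q_k]=O(\varepsilon)$.

Averages over corners are invariant under $c\mapsto c+1$. Also, $d$ is constant on $c,\dots,c+m-1$ outside a set of density $O(\varepsilon)$. Therefore
$$\operatorname{Av}\langle d^*,\kappa\rangle=\operatorname{Av}\langle d^*,\kappa_m\rangle+O(\varepsilon)\le K\operatorname{Av}|\kappa_m|+O(\varepsilon).$$
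Combining these estimates with (12) gives
$$\operatorname{Av}|\kappa|^2-2K\operatorname{Av}|\kappa_m|\le\frac1{4n}+O(\varepsilon).$$
This contradicts (3) once $\varepsilon$ is small, and the choice of $\varepsilon$ depends only on the configuration. ∎

## 7. Proof of Theorems A and B

Take $\eta$ from Proposition 9 and choose $M>3+12/\eta$. By Proposition 3, $E_M$ has no measured multisection. As explained in §1, this gives properties (1) and (2) of Theorem A. The signature vanishes by Novikov additivity, since $E^-$ is $E^+$ with the opposite orientation.

It remains to show that the monodromy is injective for large $M$. We use the annular distance $d_\alpha$ between curves that cross a curve $\alpha$. It satisfies the triangle inequality, and there is a constant $C$ such that:

- disjoint or equal curves are at distance at most $C$ [MM];
- $d_\alpha(\gamma,\phi\gamma)\ge M-C$ if $\phi$ is a multitwist that twists $M$ times about $\alpha$ [MM];
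- if $\alpha,\beta,\gamma$ pairwise cross and $d_\alpha(\beta,\gamma)>C$, then $d_\beta(\alpha,\gamma)\le C$ (Behrstock's inequality [Beh]).

Assume $M>5C$, and let $1\ne g\in\pi_1B$. If $g$ is conjugate into $\pi_1B^\pm=\Gamma$, its conjugate acts by a nontrivial matrix on the quotient $H_1(F)\to\mathbb Z^2$ given by folding and filling the holes. So $\rho(g)\neq1$.

Otherwise $g$ translates a sequence $(\beta_k)_{k\in\mathbb Z}$ of gluing lines in $\tilde B$ by a positive even amount $l$. Consecutive lines bound a common lift of $B^+$ or $B^-$. Trivialize the bundle over $\tilde B$. Let $\alpha_k$ be the component of $H$ over $\beta_k$ with index $j=1$ for odd $k$ and $j=2$ for even $k$.

By Lemma 2(b), consecutive curves $\alpha_k$ cross. If $\alpha_k$ has index $j$, then one of $\alpha_{k\pm1}$ is disjoint from $\nu_j^+$ and the other is disjoint from $\nu_j^-=\phi(\nu_j^+)$. Thus
$$d_{\alpha_k}(\alpha_{k-1},\alpha_{k+1})\ge M-3C.$$

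We show by induction on $k\ge1$ that $\alpha_0$ crosses $\alpha_k$ and $d_{\alpha_k}(\alpha_0,\alpha_{k-1})\le C$. This holds for $k=1$. If it holds for $k$, then
$$d_{\alpha_k}(\alpha_0,\alpha_{k+1})\ge M-4C>C.$$
So $\alpha_0$ crosses $\alpha_{k+1}$, and Behrstock's inequality completes the step.

Hence $\rho(g)\alpha_0=\alpha_l\ne\alpha_0$, and $\rho$ is injective. ∎

## References

- [BCS] M. Bestvina, T. Church, J. Souto, *Some groups of mapping classes not realized by diffeomorphisms*, Comment. Math. Helv. 88 (2013), 205–220.
- [Beh] J. Behrstock, *Asymptotic geometry of the mapping class group and Teichmüller space*, Geom. Topol. 10 (2006), 1523–1578.
- [Bow] J. Bowden, *On closed leaves of foliations, multisections and stable commutator lengths*, arXiv:1105.4444.
- [CM] L. Chen, V. Markovic, *Non-realizability of the Torelli group as area-preserving homeomorphisms*, arXiv:1904.09490.
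- [CS] L. Chen, N. Salter, *The Birman exact sequence does not virtually split*, arXiv:1804.11235.
- [Ham] U. Hamenstädt, *Signature of surface bundles and bounded cohomology*, arXiv:2011.05792.
- [Hil] J. A. Hillman, *Sections of surface bundles*, Geom. Topol. Monogr. 19 (2015), 1–19.
- [Kir] R. Kirby (ed.), *Problems in low-dimensional topology*, in Geometric Topology (Athens, GA, 1993), AMS/IP, 1997.
- [KM] D. Kotschick, S. Morita, *Signatures of foliated surface bundles and the symplectomorphism groups of surfaces*, arXiv:math/0305182.
- [LLSS] W. Li, D. Litt, N. Salter, P. Srinivasan, *Surface bundles and the section conjecture*, arXiv:2010.07331.
- [MM] H. Masur, Y. Minsky, *Geometry of the complex of curves II: hierarchical structure*, Geom. Funct. Anal. 10 (2000), 902–974.
- [MT] K. Mann, B. Tshishiku, *Realization problems for diffeomorphism groups*, arXiv:1802.00490.
- [MV] Y. Mitsumatsu, E. Vogt, *Foliations and compact leaves on 4-manifolds I*, Adv. Stud. Pure Math. 52 (2008), 415–442.
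- [Sal] N. Salter, *Cup products, the Johnson homomorphism, and surface bundles over surfaces with multiple fiberings*, arXiv:1404.0066.
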